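\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sm}{\mathsf m}
\newcommand{\Hel}{H_{\rm el}}
\newcommand{\dett}{\det\nolimits_2}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cut}{cut}
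\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Eliashberg equations for the Holstein model]{Derivation of the Eliashberg equations for the Holstein model in the adiabatic regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Holstein model of electrons and phonons, at a small fixed coupling and at temperatures comparable to the phonon energy. We prove that when first the volume and then the ion mass tend to infinity, the normal and anomalous Green functions converge, with a power rate, to those of Migdal--Eliashberg theory. The result covers the superconducting phase, where it implies that the pairing amplitude survives the subsequent removal of the symmetry-breaking field and that the pair susceptibility diverges. In the proof, the completion of a square is combined with a bound on quadratic Hamiltonians which is exact to second order.
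\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In conventional superconductors, the attraction between electrons is mediated by lattice vibrations. The quantitative theory of this effect goes back to Migdal \cite{Mig} and Eliashberg \cite{Eli}, who argued that all vertex corrections can be omitted from the perturbation series because ions are much heavier than electrons. The resulting equations are the standard tool for computing critical temperatures, but to our knowledge they have not been derived from a local electron--phonon Hamiltonian. The purpose of this paper is to give such a derivation.

We work with the Holstein model \cite{Hol} on $\Lambda=(\Z/L\Z)^3$. Let $h$ be the nearest-neighbor hopping operator with symbol
\[
e(k)=-2(\cos k_1+\cos k_2+\cos k_3)-\mu,\qquad k\in\T^3=[-\pi,\pi]^3 .
\]
We give $\T^3$ its normalized measure $\dd k$, so that $\bar n=2|\{e<0\}|$ is the density of the free Fermi sea. With $n_x=\sum_\sigma c^*_{x\sigma}c_{x\sigma}$, electrons in a potential $V$ have the Hamiltonian
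\[
\Hel(V,\eta)=\sum_{x,y,\sigma}h(x,y)c^*_{x\sigma}c_{y\sigma}+\sum_xV_x(n_x-\bar n)
-\eps\eta\sum_x(c^*_{x\uparrow}c^*_{x\downarrow}+c_{x\downarrow}c_{x\uparrow}).
\]
The Holstein Hamiltonian acts on the tensor product of the fermionic Fock space with $L^2(\R^\Lambda)$ and reads
\begin{equation}\label{eq:H}
H=\frac\eps2\sum_x(-\partial_{q_x}^2+q_x^2)+\Hel(g\sqrt\eps\,q,\eta).
\end{equation}
In terms of the displacements $\sqrt\eps q_x$, the ions have mass $\eps^{-2}$, while the spring constant and the coupling $g$ do not depend on $\eps$. Thus $\eps\to0$ is the \emph{adiabatic regime}. The parameter $\eta>0$ is a symmetry-breaking field.

Let $\langle\cdot\rangle$ be the Gibbs state of $H$ at temperature $\eps T$, and let $c(t)=e^{tH/\eps}ce^{-tH/\eps}$. The normal and anomalous Green functions are
\begin{align*}
G(\omega,x)&=\frac1\eps\int_0^{1/T}e^{-i\omega t}\langle c_{x\uparrow}(t)c^*_{0\uparrow}\rangle\,\dd t,\\
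F(\omega,x)&=-\frac1\eps\int_0^{1/T}e^{-i\omega t}\langle c_{x\uparrow}(t)c_{0\downarrow}\rangle\,\dd t .
\end{align*}
Throughout, $\omega\in\pi T(2\Z+1)$ and $\nu\in2\pi T\Z$ denote Matsubara frequencies.

Migdal--Eliashberg theory predicts $G$ and $F$ from an equation on the Fermi surface $\cF=\{e=0\}$, which carries the measure $\dd\varrho=\delta(e(k))\dd k$. The phonon propagator, dressed by the Lindhard function $\chi$, is
\begin{equation}\label{eq:lambda}
\lambda(\nu,p)=\frac{g^2}{1+\nu^2-g^2\chi(p)},\qquad
\chi(p)=2\int\frac{\1(e(k)e(k+p)<0)}{|e(k)|+|e(k+p)|}\,\dd k .
\end{equation}
It defines the operator
\[
(\cK f)(\omega,k)=\pi T\sum_{\omega'}\int_\cF\lambda(\omega-\omega',k-k')f(\omega',k')\,\dd\varrho(k').
\]
The two \emph{Eliashberg equations} are the real and imaginary parts of
\begin{equation}\label{eq:El}
Z=\eta+i\omega+\cK S,\qquad S=Z/|Z| .
\end{equation}
Here $\Re Z$ is the pairing self-energy and $\Im Z$ is the renormalized frequency. For $\eta>0$ there is exactly one solution with $\Re Z>0$ (Lemma \ref{lem:El}). For $\eta=0$ there is always the normal solution $Z_{\rm n}=i(\omega+\cK\,{\rm sgn}\,\omega)$, and the theory predicts superconductivity when
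\begin{equation}\label{eq:crit}
|Z_{\rm n}|-\cK\quad\text{is not a non-negative operator.}
\end{equation}
For every small $g>0$, this condition holds for small $T$ and fails for large $T$.

The range of validity of \eqref{eq:El} for the Holstein model has been examined numerically and diagrammatically; see \cite{Est,CAEK}. The equations themselves were recast as a classical spin system in \cite{YA}, and rigorous bounds on their critical temperature are given in \cite{KAY}. The simpler BCS functional is well understood \cite{HS}, and it is known to be exact for interactions of mean-field type \cite{BP}. For Holstein's Hamiltonian, rigorous results include the uniqueness of the ground state \cite{FL} and the charge order of the static model at half filling \cite{LM}. Another classical resummation, the random phase approximation, has been justified for the energy in the mean-field regime \cite{BNPSS,CHN}, with a recent upper bound in infinite volume \cite{BLPS}. None of these works connects \eqref{eq:H} with \eqref{eq:El}.

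\subsection*{Main result}
We exclude half filling, where the Fermi surface is nested, and the van Hove points.

\begin{theorem}[Validity of Migdal--Eliashberg theory]\label{thm:main}
Let $0<|\mu|<6$ and $|\mu|\ne2$. There are $g_0,\delta>0$, depending only on $\mu$, with the following property. Let $0<g\le g_0$, $T>0$ and $0<\eta\le1$, and let $Z$ be the solution of \eqref{eq:El} with $\Re Z>0$. Then for every $\omega$ and $x\in\Z^3$,
\begin{align*}
G(\omega,x)&={\rm p.v.}\int\frac{e^{ik\cdot x}}{e(k)}\,\dd k-i\pi\int_\cF e^{ik\cdot x}\,\Im S(\omega,k)\,\dd\varrho(k)+O(\eps^\delta),\\
F(\omega,x)&=\pi\int_\cF e^{ik\cdot x}\,\Re S(\omega,k)\,\dd\varrho(k)+O(\eps^\delta)
\end{align*}
as $\eps\to0$, uniformly in $L\ge L_0(\eps)$.
\end{theorem}

Since $g_0$ depends neither on $T$ nor on $\eta$, the superconducting transition lies within the range of the theorem.

\begin{corollary}\label{cor}
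Let $\mu$, $g$, $T$ be as in Theorem \ref{thm:main}. For every $\omega$, the limit
\[
\lim_{\eta\downarrow0}\ \lim_{\eps\to0}\ \liminf_{L\to\infty}F(\omega,0)
\]
exists. It is positive if \eqref{eq:crit} holds, and zero otherwise. If \eqref{eq:crit} holds, then the pair susceptibility of the model without symmetry-breaking field diverges:
\[
\lim_{\eps\to0}\ \liminf_{L\to\infty}\ \partial_\eta F(\omega,0)\big|_{\eta=0}=+\infty .
\]
\end{corollary}

Some restriction on $g$ is needed. The propagator \eqref{eq:lambda} is singular once $g^2\max\chi\ge1$, and simulations indicate an earlier breakdown through the formation of bipolarons \cite{Est}. We do not determine the optimal $g_0$. Note also that, as in a Kac limit, $\eps\to0$ is taken before $\eta\to0$. We make no claim about long-range order at a fixed ion mass.

\subsection*{Proof strategy}
In \cite{NNRT}, Nam, Napi\'orkowski, Ricaud and Triay treat a trapped Bose gas by completing a square, which leaves a quadratic Hamiltonian. They bound this Hamiltonian by its \emph{exact} second order term plus a remainder of higher order. The simpler bound known before has the wrong constant and would not suffice. (Squares have since been completed for fermions as well \cite{CHN,GHNS}.) The first of our two steps resembles this scheme.

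\begin{itemize}
\item Along a fixed phonon path the electrons have a quadratic Hamiltonian, and they contribute a determinant to the weight of the path. We complete the square in the phonon field with the second order term of this determinant, which gives a Gaussian measure $\gamma$. Carleman's inequality $\log|\dett(1+X)|\le\frac12\|X\|_2^2$ has the wrong second order term. We replace it by Theorem \ref{thm:det}, a fermionic counterpart of the bound in \cite{NNRT} which also tolerates large fields. It follows that the true phonon measure has entropy $O(\eps^{1-3\delta})$ per site relative to $\gamma$.

\item This entropy bound allows us to replace the phonons by a Gaussian field, apart from a static and slowly varying component. The averaged Green function then solves a Dyson equation without vertex corrections, up to a small error. We show that the static component does not affect local quantities, and that the Dyson equation is stable for every $\eta>0$.
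\end{itemize}

The second step borrows from random matrix theory. The Nambu operator is Girko's Hermitization \cite{Gir} of $\eps\partial_t+h+V$, with $\eps\eta$ as the imaginary part of the spectral parameter. From this point of view \eqref{eq:El} is a matrix Dyson equation, and its stability comes from the Ward identity, as in \cite{AEK}. The vertex corrections are controlled by the covariance parameter of Bandeira, Boedihardjo and van Handel \cite{BBH}. Related arguments for the Anderson model appear in \cite{BDH}.

\bigskip
\noindent{\bf Organization of the paper.} Section \ref{sec:pre} collects what we need about the Fermi surface, the Eliashberg equations and the path integral. The entropy bound is established in Section \ref{sec:ent}. Section \ref{sec:green} contains the analysis of the Green function and the proofs of the main results.

\section{Preliminaries}\label{sec:pre}

Constants $C_0$ and exponents $c>0$ depend only on $\mu$. Constants $C$ may also depend on $g,T,\eta,\delta$ and on the point $(\omega,x)$ in Theorem \ref{thm:main}. We put
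\[
\ell=\log(1/\eps),\qquad K=\eps^{-\delta},
\]
where $\delta>0$ is chosen last, small compared with all exponents $c$. We write $a\prec b$ if $a\le CK^{C_0}b$. We always assume that $\eps$ is small and that $L\ge\eps^{-2}$ is large depending on $\eps$. The symbol $\int_k$ is the average over $k\in(2\pi/L)\Lambda$. We write $\|\cdot\|_r$ for Schatten norms, and $\|V\|$ for the $L^2$ norm of a function $V$. For regularized determinants we refer to \cite[Chapter 9]{Sim}.

\subsection{The Fermi surface}
By our assumption on $\mu$, $\nabla e\ne0$ on $\cF$. Hence $|\{|e|\le s\}|\le C_0s$, and the part of this set in a ball of radius $r$ has measure at most $C_0sr^2$. We abbreviate $e=e(k)$ and $e'=e(k+p)$.

\begin{lemma}[Absence of nesting]\label{lem:nest}
There is $\theta\in(0,1)$ such that for all $s,s'>0$ and $p\in\T^3\setminus\{0\}$,
\begin{equation}\label{eq:nest}
|\{k:|e|\le s,\ |e'|\le s'\}|\le C_0|p|^{-\theta}(ss')^{(1+\theta)/2}.
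\end{equation}
Moreover, $\chi$ extends to a H\"older continuous function on $\T^3$.
\end{lemma}

\begin{proof}
We have $e'-e=|p|\psi$, where $\psi=\sum_j(a_j\cos k_j+b_j\sin k_j)$ and $C_0^{-1}\le|(a,b)|\le C_0$. No function of this form vanishes on an open subset of $\cF$. Indeed, on such a set $\nabla\psi$ would be parallel to $\nabla e$, so that $a_j-b_j\cot k_j$ would not depend on $j$. Near a generic point any two of the $k_j$ are coordinates on $\cF$, and therefore $b=0$ and $a_1=a_2=a_3$. But then $\psi=-a_1\mu/2\neq0$ on $\cF$.

By analyticity and compactness, the order of vanishing of $\psi|_\cF$ is bounded uniformly in $(a,b)$ and $k$. The one-dimensional sublevel set estimate gives $\varrho(|\psi|\le t)\le C_0t^\beta$ for some $\beta>0$. For $s\le s'$, the left side of \eqref{eq:nest} is thus bounded both by $C_0s$ and by $C_0s'(s'/|p|)^\beta$. A weighted geometric mean of the two bounds gives \eqref{eq:nest} with $\theta=\beta/(2+\beta)$.

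On the set $ee'\le0$ we have $|e|+|e'|\le C_0|p|$. Hence dyadic decompositions yield
\begin{equation}\label{eq:bubble}
\int\frac{\dd k}{(|e|+s)(|e'|+s')}\le \frac{C_0}{|p|^{\theta}(ss')^{(1-\theta)/2}},\qquad
\int\frac{\1(ee'\le0)\,\dd k}{|e|+|e'|+s}\le C_0 .
\end{equation}
The formula $\chi(p)=2\int_0^1\int\delta((1-t)e+te')\,\dd k\,\dd t$ shows that $\chi$ is smooth near $p=0$. Elsewhere we use
\begin{equation}\label{eq:chi}
\chi(p)=\frac1\pi\int_\R\int\frac{s^2-ee'}{(e^2+s^2)(e'^2+s^2)}\,\dd k\,\dd s .
\end{equation}
The region $|s|\le s_0$ contributes $O((s_0/|p|)^\theta)$, and the rest has Lipschitz constant $O(s_0^{-2})$. Optimizing over $s_0$ gives H\"older continuity.
\end{proof}

Since $e$ is Lipschitz, the volume bounds and \eqref{eq:bubble} also hold for $\int_k$ when $r,s,s'\ge\eps$. For $g_0$ small, $\lambda$ is positive and $\|\lambda(\nu,\cdot)\|_{C^{2\alpha}}\le C_0(1+\nu^2)^{-1}$ for some $\alpha\in(0,1/2)$, which we fix.

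\subsection{Eliashberg theory}
We use the scalar product of $L^2(T\sum_\omega\int\dd\varrho)$, in which $\cK$ is bounded and symmetric. Let $\cL_Z=|Z|-\cK$, as a quadratic form.

\begin{lemma}\label{lem:El}
For $\eta>0$, equation \eqref{eq:El} has a unique solution with $\Re Z>0$. As $\eta\downarrow0$ it converges, uniformly for each $\omega$, to a solution $Z_0$ with $|Z_0|\ge|\omega|$. If \eqref{eq:crit} holds, then $\Re Z_0>0$ everywhere, and otherwise $Z_0=Z_{\rm n}$. Condition \eqref{eq:crit} holds for small $T$ and fails for large $T$.
\end{lemma}

\begin{proof}
The functions $\cK S(\omega,\cdot)$ with $|S|\le1$ are bounded in $C^{2\alpha}(\T^3)$, and $\Re\cK S\ge0$ if $\Re S\ge0$. Existence thus follows from the Schauder--Tychonoff theorem. Since $\cL_Z\Re S=\eta$, the Schur test with the weight $\Re S$ gives $\cL_Z\ge\eta$. For two solutions, $f=S-S'=O(|\omega|^{-1})$ satisfies $2\Re\bar f(Z-Z')=(|Z|+|Z'|)|f|^2$. Therefore
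\begin{equation}\label{eq:uniq}
\langle f,(\cL_Z+\cL_{Z'})f\rangle=0,
\end{equation}
which proves uniqueness. In particular, $y=\Im S$ is odd in $\omega$.

On odd functions, $\cK$ acts through the positive kernel $\lambda(\omega-\omega',\cdot)-\lambda(\omega+\omega',\cdot)$, where $\omega,\omega'>0$. Testing $\cL_Zy=\omega$ on $\{\omega>0\}$ with the negative part $y_-$ gives $0\le-\eta\|y_-\|^2$. Hence $\Im Z\ge\omega$ for $\omega>0$.

By compactness there are limit points as $\eta\downarrow0$. Each of them solves \eqref{eq:El} with $\eta=0$ and satisfies $\Re Z\ge0$ and $\cL_Z\ge0$. Its imaginary part is odd and at least $\omega$ for $\omega>0$. There is only one solution with these properties. Indeed, the Schur test with the weight $y$ gives $\cL_Z\ge|\omega|$ on odd functions, so that \eqref{eq:uniq} forces $\Im S=\Im S'$, and then $S=S'$. Thus $Z_0$ exists, and it equals $Z_{\rm n}$ if and only if $\cL_{Z_{\rm n}}\ge0$. If $Z_0\ne Z_{\rm n}$, then $\Re S_0\not\equiv0$ and $\Re Z_0=\cK\Re S_0>0$.

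Finally, $|Z_{\rm n}|=|\omega|+\pi T\sum_{|\nu|<|\omega|}\int\lambda(\nu,k-k')\dd\varrho(k')$. The term $\nu=0$ dominates the part $\omega'=\omega$ of $\cK$, and the rest of $\cK$ has norm $O(1/T)$. So $\cL_{Z_{\rm n}}\ge0$ for large $T$. For $f=|\omega|^{-1}\1(|\omega|\le1)$ and $T\to0$, we have $\langle f,|Z_{\rm n}|f\rangle\le C_0|\log T|$, whereas $\langle f,\cK f\rangle\ge C_0^{-1}g^2|\log T|^2$.
\end{proof}

\subsection{Path integral formalism}
Let $\gamma_0$ be the centered Gaussian measure on $1/T$-periodic paths $\phi:\R\to\R^\Lambda$ with covariance $(1-\partial_t^2)^{-1}$. Put $V=V_\phi=g\sqrt\eps\phi$. By the Feynman--Kac formula, the partition function of $H$ is that of the free oscillators times $\int w_\eta\,\dd\gamma_0$, where $w_\eta$ is the trace of a time-ordered exponential,
\[
w_\eta(\phi)=\Tr\,\mathcal T\exp\Big(-\frac1\eps\int_0^{1/T}\Hel(V(t),\eta)\,\dd t\Big).
\]
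In the Nambu variables $(c_{x\uparrow},c^*_{x\downarrow})$, the operator $\Hel$ is, up to a constant, the second quantization of the real matrix $b(t)=(h+V(t))\sigma_3-\eps\eta\sigma_1$, where $\sigma_j$ are the Pauli matrices. As in \cite{BSS}, $w_\eta$ is then a positive multiple of $\det(1+\mathcal Te^{-\int b/\eps})$, and the two-point function along the path is the kernel of $(\partial_t+b/\eps)^{-1}$ with antiperiodic boundary conditions.

Let $\Omega=-i\partial_t$ on antiperiodic functions, and write $[z]=\Re z-i\sigma_1\Im z$ for $z\in\C$. On $L^2([0,1/T]\times\Lambda;\C^2)$ we define
\[
\sD_\eta(V)=-\sigma_1(\eps\partial_t+b)=\eps\eta-i\eps\Omega\sigma_1+i(h+V)\sigma_2,\qquad \sG_\eta(V)=\sD_\eta(V)^{-1}.
\]
Since $\Re\sD_\eta=\eps\eta$, we have $\Re\sG_\eta\ge0$ and $\|\sG_\eta\|\le(\eps\eta)^{-1}$. This remains true if $V$ is replaced by any bounded self-adjoint operator acting trivially on $\C^2$. If that operator commutes with $\Omega$, then also
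\begin{equation}\label{eq:static}
\sD_\eta^*\sD_\eta=(h+V)^2+\eps^2(\Omega^2+\eta^2).
\end{equation}
In particular $w_\eta$ never vanishes, and it is positive by continuity. Let $\PP_\eta$ be the probability measure proportional to $w_\eta\gamma_0$. It is invariant under translations in space and time. Writing $B_\omega$ for the diagonal block of an operator $B$ at frequency $\omega$, we have
\begin{equation}\label{eq:rep}
F(\omega,x)=\E_{\PP_\eta}\sG_\eta(V)_\omega(x,0)_{11},\qquad G(\omega,x)=-\E_{\PP_\eta}\sG_\eta(V)_\omega(x,0)_{12}.
\end{equation}

The next lemma is a form of Gaussian domination; compare \cite{DLS}.

\begin{lemma}\label{lem:time}
For $a\in\R^\Lambda$ and $0\le t\le1/T$ we have $\E_{\PP_\eta}e^{a\cdot(\phi(t)-\phi(0))}\le e^{|a|^2t/2}$. Consequently, each moment of the $\frac25$-H\"older seminorm of $\phi_x$ is bounded uniformly in $\eps,\eta,L$.
\end{lemma}

\begin{proof}
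Let $H'=H/\eps$. The expectation equals
\[
e^{|a|^2t/2}\,\Tr\big(e^{-(1/T-t)H'}e^{-t(H'+a\cdot\nabla_q)}\big)\big/\Tr e^{-H'/T}.
\]
For imaginary $a$ this follows by conjugating with $e^{a\cdot q}$, and both sides are entire in $a$. For real $a$, the operator $a\cdot\nabla_q$ generates a unitary group. By Trotter's formula and H\"older's inequality, $\|e^{-t(H'+a\cdot\nabla_q)}\|_r\le\|e^{-tH'}\|_r$ for $r=1/(tT)$. A second use of H\"older's inequality bounds the quotient by one. The last claim follows from Kolmogorov's criterion.
\end{proof}

\subsection{Gaussian measures}
Let $\gamma$ be a Gaussian measure on a separable Hilbert space with covariance at most $2$, and let $\Ent(\PP|\gamma)$ denote the relative entropy. Talagrand's inequality \cite{Tal,FU} provides a coupling of $\phi\sim\PP$ and $\phi'\sim\gamma$ with
\begin{equation}\label{eq:T2}
\E\|\phi-\phi'\|^2\le4\Ent(\PP|\gamma).
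\end{equation}
For a centered Gaussian self-adjoint operator $A$, the non-commutative Khintchine inequality \cite{Buc} states that
\begin{equation}\label{eq:NCK}
\E\Tr A^{2j}\le(2j-1)!!\,\Tr(\E A^2)^j,\qquad j\in\mathbb N .
\end{equation}
Finally, let $V$ be a centered stationary potential whose covariance has the symbol $\eps a(\nu,p)$. If $B$ commutes with $\Omega$, then so does $\E\,VBV$, and
\begin{equation}\label{eq:VBV}
(\E\,VBV)_\omega=\eps T\sum_{\omega'}\int_pa(\omega-\omega',p)\,e^{ip\cdot x}B_{\omega'}e^{-ip\cdot x}.
\end{equation}
If $B\ge0$ and $a\le C(1+\nu^2)^{-1}$, this implies
\begin{equation}\label{eq:diag}
\|(\E\,VBV)_\omega\|\le C\eps\sum_{\omega'}\frac{\max_x|B_{\omega'}(x,x)|}{1+(\omega-\omega')^2}.
\end{equation}

\section{Entropy bound}\label{sec:ent}

This section shows that the phonon field is nearly Gaussian.

\begin{lemma}[Entropy bound]\label{lem:ent}
There is a function $0\le\chi_\eps(\nu,p)\le C_0$ with
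\begin{equation}\label{eq:chieps}
|\chi_\eps(\nu,p)-\chi(p)|\le C\eps^{\theta/10}\qquad\text{for }|p|\ge\eps^{1/10},\ |\nu|\le\eps^{-1/2},
\end{equation}
such that, for $g\le g_0$, the centered Gaussian measure $\gamma$ with covariance $(1+\nu^2-g^2\chi_\eps)^{-1}$ satisfies
\[
\Ent(\PP_\eta|\gamma)\le C\eps K^3|\Lambda|
\]
for all $0<\eta\le1$. Here $C$ does not depend on $\eta$.
\end{lemma}

\subsection{Completing the square}
We expand around the large auxiliary field $\eta=K$. Put $\Delta=\eps K$ and
\[
W_0=(h^2+\eps^2\Omega^2+\Delta^2)^{-1/4}.
\]
Then $\mathcal O=W_0\sD_K(0)W_0$ is unitary, and
\begin{equation}\label{eq:W0}
W_0^2\le\Delta^{-1},\qquad\int_kW_0^2\le C_0\ell,\qquad T\sum_\omega\int_kW_0^4\le C_0\ell/\eps .
\end{equation}
The last bound implies, for every potential $V$,
\begin{equation}\label{eq:HS}
\|W_0VW_0\|_2^2\le\Tr W_0^4V^2\le C_0\ell\eps^{-1}\|V\|^2 .
\end{equation}
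For $0<\eta\le2K$ let
\[
X_\phi=i\mathcal O^*W_0V_\phi\sigma_2W_0,\qquad B_\eta=\eps(\eta-K)\mathcal O^*W_0^2 .
\]
We have $\|B_\eta\|\le1$ and $\|B_\eta\|_2^2\le C\eps K^2\ell|\Lambda|$. Moreover,
\begin{equation}\label{eq:w}
\log\frac{w_\eta(\phi)}{w_K(0)}=\log\dett(1+X_\phi+B_\eta)+a\int\sum_xV_x\,\dd t+\eps^2K(\eta-K)\Tr W_0^4
\end{equation}
with $|a|\le CK$. To see this, consider the segment from $(0,K)$ to $(\phi,\eta)$. By Wick's rule, $\log w$ and $\log\dett$ have the same second derivative $-\Tr(\sG\dot\sD)^2$ along it. The last two terms are the first derivative of $\log w$ at $(0,K)$. Explicitly, $\eps a=\bar n-\int_k(1-f(e))$, where
\[
f(e)=2\eps T\sum_\omega\frac e{E^2+\eps^2\omega^2}=\frac eE\tanh\frac E{2\eps T},\qquad E=\sqrt{e^2+\Delta^2}.
\]
For $K\ge T$ we have $0\le f'\le C_0\Delta^2E^{-3}$ and $|f(e)-{\rm sgn}\,e|\le C_0\Delta^2E^{-2}$, whence the bound on $a$.

The second order term of $\log w_K$ is
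\[
\cQ(\phi)=-\frac12\Tr X_\phi^2=\frac{g^2}2\langle\phi,\chi_\eps\phi\rangle,
\]
where, with $s=\eps\omega$ and $s'=\eps(\omega+\nu)$,
\[
\chi_\eps(\nu,p)=2\eps T\sum_\omega\int_k\frac{ss'+\Delta^2-ee'}{(e^2+s^2+\Delta^2)(e'^2+s'^2+\Delta^2)} .
\]
This is the density response function of $\Hel(0,K)$, so its spectral representation gives
\[
0\le\chi_\eps(\nu,p)\le\chi_\eps(0,p)=\int_k\frac{f(e)-f(e')}{e-e'} .
\]
If $ee'>0$, the quotient is at most $C_0\Delta^2(E^{-3}+E'^{-3})$. Otherwise it is at most $C_0(|e|+|e'|+\Delta)^{-1}$. Thus $\chi_\eps\le C_0$ by \eqref{eq:bubble}.

To prove \eqref{eq:chieps} we compare with \eqref{eq:chi}. By \eqref{eq:bubble}, the region $|s|\le\eps^{1/5}$ contributes $O(\eps^{\theta/10})$ to both expressions. Outside this region the gradient of the integrand in $(e,e',s,s',\Delta)$ is $O(|s|^{-3})$, so the remaining parts differ by $O(\eps^{1/2-2/5})$.

For $g_0$ small, $\cQ$ can therefore be absorbed into the quadratic form of $\gamma_0$. The measure $\gamma\propto e^{\cQ}\gamma_0$ has covariance at most $2(1+\nu^2)^{-1}$, and
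\[
\PP_\eta\propto e^{R_\eta}\gamma,\qquad R_\eta=\log\big(w_\eta/w_K(0)\big)-\cQ .
\]
By \eqref{eq:diag} and \eqref{eq:W0} we have $\E_\gamma(W_0VW_0)^2\le C\eps\ell W_0^2$. Hence \eqref{eq:NCK} gives
\begin{equation}\label{eq:mom}
\E_\gamma\|X_\phi\|_{2j}^{2j}\le C_j\eps\ell^{j+1}K^{2-j}|\Lambda|,\qquad j\ge2 .
\end{equation}

\subsection{A general bound for determinants}
In our application of the following theorem, $X$ comes from a typical Gaussian field and $Y$ from the deviation of the true field from it. No smallness is assumed.

\begin{theorem}[Second order bound for determinants]\label{thm:det}
Let $X,Y$ be Hilbert--Schmidt operators and let $\tau>0$. Assume that
\begin{itemize}
\item[(i)] for every $t>0$, at most $\tau t^{-2}$ singular values of $Y$ exceed $t$;
\item[(ii)] $\log|\dett(1+tY)|\le\tau$ for $1\le t\le2$.
\end{itemize}
Then, with a universal constant $C_0$,
\begin{multline*}
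\log|\dett(1+X+Y)|\le\Re\Tr\Big(-\frac12X^2-XY+\frac13X^3\Big)\\
+C_0\big(\tau+\|X\|_4^4+\|X\|_4^2\|Y\|_2\big).
\end{multline*}
\end{theorem}

\begin{proof}
Write $X=X_1+X_2$ with $X_1=X\1(|X|\le1/4)$, and split $Y$ in the same way. Then, using (i) for the second bound,
\[
\|X_2\|_1+\|X_2\|_2^2\le C_0\|X\|_4^4,\qquad\|Y_2\|_1+\|Y_1\|_r^r\le C_0\tau\quad(r\ge8/3).
\]
If $\|B\|<1$ and $B'$ is trace class, then
\begin{equation}\label{eq:det1}
\Big|\frac{\dett(1+B+B')}{\dett(1+B)}\Big|=\big|\det(1+(1+B)^{-1}B')e^{-\Tr B'}\big|\le\exp\frac{2\|B'\|_1}{1-\|B\|}.
\end{equation}
We take $B=X_1+Y_1$ and $B'=X_2+Y_2$, and expand $\Tr\log(1+B)$. This gives
\[
\log|\dett(1+X+Y)|\le\Re\Tr\Big(-\frac12B^2+\frac13B^3\Big)+C_0(\tau+\|X\|_4^4).
\]
The mixed cubic terms obey
\[
|\Tr X_1^2Y_1|\le\|X\|_4^2\|Y\|_2,\qquad|\Tr X_1Y_1^2|\le\|X\|_4^4+\|Y_1\|_{8/3}^{8/3},
\]
and $|\Tr Y_1^3|\le C_0\tau$. Replacing $X_1$ by $X$ in $\Tr X_1^2$ and $\Tr X_1^3$ costs $C_0\|X\|_4^4$. Also
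\[
|\Tr(XY-X_1Y_1)|\le\|X_2\|_2\|Y\|_2+\|Y_2\|_1 .
\]

It remains to show that $-\Re\Tr Y_1^2\le C_0\tau$. The function
\[
\psi(t)=\dett(1+tY)/\dett(1+tY_1)
\]
is analytic for $|t|<3$, with $\psi(0)=1$ and $\log|\psi|\le C_0\tau$ by \eqref{eq:det1}. By the two-constants theorem in the disc slit along $[1,2]$, there is $t\in[1,2]$ with $\log|\psi(t)|\ge-C_0\tau$. For this $t$, (ii) gives $\log|\dett(1+tY_1)|\le C_0\tau$. The left side equals $-\frac12t^2\Re\Tr Y_1^2+O(\|Y_1\|_3^3)$, and the claim follows.
\end{proof}

\subsection{Estimates for arbitrary potentials}
The bound \eqref{eq:HS} loses a logarithm, which we cannot afford at fixed $g$. The next lemma has no such loss. Part (i) is Cwikel's estimate, which we prove by the method of Rumin and Frank \cite{Rum,Fra}. Part (ii) rests on a lattice version of an inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}.

\begin{lemma}\label{lem:hyp}
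For every continuous path $\xi$, the operator $Y=X_\xi$ satisfies the assumptions of Theorem \ref{thm:det} with $\tau=C_0g^2\|\xi\|^2+C\eps K^3|\Lambda|$.
\end{lemma}

\begin{proof}
Let $V=V_\xi$, so that $\|V\|^2=g^2\eps\|\xi\|^2$.

\subsubsection*{Proof of {\rm(i)}}
We may ignore the factor $\C^2$. Let $r$ be the rank of $Q=\1(W_0|V|W_0>t)$, and let $\rho$ be the space-time density of $W_0QW_0$. The operator $W_0^2\1(W_0^{-2}\le s)$ has density at most $C_0s/\eps$. By the triangle inequality,
\[
r=\int_0^\infty\|QW_0\1(W_0^{-2}>s)\|_2^2\,\dd s\ge\int_0^\infty\Big\|\big(\sqrt\rho-\sqrt{C_0s/\eps}\big)_+\Big\|^2\dd s=\frac{\eps\|\rho\|^2}{6C_0}.
\]
Since $tr\le\|V\|\|\rho\|$, we get $r\le C_0g^2\|\xi\|^2t^{-2}$. At most $2r$ singular values of $W_0VW_0$ exceed $t$.

\subsubsection*{A static bound}
Let $P_-=\1(h\le0)=1-P_+$ on $\ell^2(\Lambda)$. For $0\le\Gamma\le1$ put $Q=\Gamma-P_-$ and $Q_\pm=\pm P_\pm QP_\pm$. Then $0\le Q_\pm\le1$ and $Q^2\le Q_++Q_-$. Since at most $C_0\eps|\Lambda|$ modes have $|e|\le\eps$,
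\[
\mathcal I:=\Tr(|h|+\eps)(Q_++Q_-)\le2\Tr hQ+C_0\eps^2|\Lambda| .
\]
As in the proof of (i),
\[
\mathcal I\ge\sum_x\int_0^\infty\big(\sqrt{Q_\pm(x,x)}-\sqrt{C_0s}\big)_+^2\dd s\ge C_0^{-1}\sum_xQ_\pm(x,x)^2 .
\]
For $U\in\ell^2(\Lambda)$, the Cauchy--Schwarz inequality in momentum space and \eqref{eq:bubble} give
\[
|\Tr UP_+QP_-|^2\le C_0\|U\|^2\Tr(|h|+\eps)Q^2\le C_0\|U\|^2\mathcal I.
\]
Hence $\sum_xQ(x,x)^2\le C_0\mathcal I$. We now complete the square in $Q(x,x)$ and use $2P_-(x,x)=\bar n+O(1/L)$. With $E_0=2\Tr hP_-$, the result is
\begin{equation}\label{eq:FLLS}
\Hel(U,0)\ge E_0-C_0\|U\|^2-C_0\eps^2|\Lambda| .
\end{equation}

\subsubsection*{Proof of {\rm(ii)}}
By H\"older's inequality for traces,
\[
\log w_K(\xi)\le T\int_0^{1/T}\log\Tr e^{-\Hel(V(t),K)/(\eps T)}\,\dd t .
\]
We write $2\Hel(V,K)=\Hel(2V,0)+\Hel(0,2K)$ and apply \eqref{eq:FLLS} to the first term. The second term has excitation energies $\sqrt{e^2+4\Delta^2}$ and ground state energy at least $E_0-C\Delta^2\ell|\Lambda|$. Since also $\log w_K(0)\ge-E_0/(\eps T)$, we obtain
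\[
\log\big(w_K(\xi)/w_K(0)\big)\le C_0g^2\|\xi\|^2+C\eps K^3|\Lambda| .
\]
For $|a|\le CK\ell$ we have
\begin{equation}\label{eq:lin}
\Big|a\int\sum_x(V_\xi)_x\,\dd t\Big|\le g^2\|\xi\|^2+C\eps K^3|\Lambda| .
\end{equation}
Now (ii) follows from \eqref{eq:w} with $\eta=K$, on replacing $\xi$ by $t\xi$.
\end{proof}

\subsection{Conclusion of entropy bound}

\begin{proof}[Proof of Lemma \ref{lem:ent}]
Let $\Psi(\eta)=\log\E_\gamma e^{R_\eta}$. Up to a constant this is the logarithm of the partition function of $H$, so it is convex in $\eta$. In finite volume $R_\eta$ is bounded above by an affine function of $\|\phi\|$, and hence $\Ent(\PP_\eta|\gamma)=\E_{\PP_\eta}R_\eta-\Psi(\eta)$ is finite.

\subsubsection*{Upper bound on $\Psi$}
Let $0<\eta\le2K$, take the coupling \eqref{eq:T2}, and put $\xi=\phi-\phi'$. We apply Theorem \ref{thm:det} to \eqref{eq:w} with $X=X_{\phi'}+B_\eta$ and $Y=X_\xi$. The second order terms are
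\[
\Tr\Big(-\frac12X^2-XY\Big)=\cQ(\phi)-\cQ(\xi)-\Tr B_\eta X_\phi-\frac12\Tr B_\eta^2 .
\]
The first one cancels in $R_\eta$, and $\cQ(\xi)\ge0$. The third one has the same form as the linear term in \eqref{eq:w}, with a coefficient $O(K\ell)$. Both linear terms are controlled by \eqref{eq:lin}, since $\E\phi'=0$.

Next, $\E\Tr X_{\phi'}^3=0$, and the other terms of $\Tr X^3$ are bounded by $C_0(\|X_{\phi'}\|_4^4+\|B_\eta\|_2^2)$. By \eqref{eq:HS},
\[
\|X\|_4^2\|Y\|_2\le\ell\|X\|_4^4+C_0g^2\|\xi\|^2 .
\]
Using \eqref{eq:mom} we arrive at $\E_{\PP_\eta}R_\eta\le C_0g^2\E\|\xi\|^2+C\eps K^3|\Lambda|$. If $8C_0g_0^2\le1$, then \eqref{eq:T2} gives
\begin{equation}\label{eq:upper}
\Psi(\eta)+\tfrac12\Ent(\PP_\eta|\gamma)\le C\eps K^3|\Lambda| .
\end{equation}

\subsubsection*{Lower bound on $\Psi$}
By Jensen's inequality and \eqref{eq:w}, with $X=X_\phi$,
\[
\Psi(K)\ge\E_\gamma R_K=\int_0^1t^2\,\E_\gamma\Tr X^3(1+tX)^{-1}\,\dd t .
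\]
We expand the inverse to a fixed high order. The polynomial terms have zero mean if their degree is odd. Otherwise they are $O(\eps\ell^3|\Lambda|)$ by \eqref{eq:mom}. For the remainder $\Tr X^{j+2}(1+tX)^{-1}$ we use
\[
\|X(1+tX)^{-1}X\|_2=\|W_0V\sG_K(tV)VW_0\|_2\le\eps^{-1}\|VW_0\|_4^2
\]
and $\E_\gamma\|VW_0\|_4^4\le\E_\gamma\Tr W_0^4V^4\le|\Lambda|$. The mean of the remainder is thus at most $\eps^{-1}(|\Lambda|\,\E_\gamma\|X\|_{2j}^{2j})^{1/2}$ in modulus, which is $O(\eps|\Lambda|)$ for $j$ large depending on $\delta$. Hence $\Psi(K)\ge-C\eps K^3|\Lambda|$.

\subsubsection*{Conclusion}
For $0<\eta\le1$, convexity and \eqref{eq:upper} give
\[
\Psi(\eta)\ge2\Psi(K)-\Psi(2K-\eta)\ge-C\eps K^3|\Lambda|.
\]
Together with \eqref{eq:upper} at $\eta$, this proves the lemma.
\end{proof}

\section{The Green function}\label{sec:green}

For $f\in C^\alpha(\T^3)$ and a function $Z$ on $\T^3$ with $\Re Z>0$, define the $2\times2$ matrix
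\[
\sm_Z(f)=-i\sigma_2\,{\rm p.v.}\int\frac fe\,\dd k+\pi\int_\cF f\,\big[\bar Z/|Z|\big]\,\dd\varrho .
\]
Note that $|\sm_Z(f)|\le C_0\|f\|_{C^\alpha}$. We prove the following statement, in which the field in the measure may differ from the field in the resolvent.

\begin{lemma}[Averaged resolvent]\label{lem:green}
Let $0<\eta\le1$ and let $Z$ solve \eqref{eq:El} with $\Re Z>0$. For fixed $\omega_0$ and $x$, and uniformly in $0<\eta_0\le1$,
\[
\E_{\PP_{\eta_0}}\sG_\eta(V)_{\omega_0}(x,0)=\sm_{Z(\omega_0,\cdot)}(e^{ik\cdot x})+O(K^{-1}).
\]
\end{lemma}

Throughout this section,
\[
N=\eps^{-5/8},\qquad p_0=\eps^{7/20},\qquad P=\1(|\Omega|\le N),\qquad\Pi=\1(\Omega=\omega_0).
\]

\subsection{Slowly varying potentials}
The entropy bound does not exclude a static potential of long wavelength which is somewhat larger than $\eps$. The next lemma shows that such a potential is invisible locally. Its proof is a variant of Mourre's differential inequality \cite{Mou}.

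\begin{lemma}\label{lem:slow}
There is $c_0>0$, depending only on $\alpha$, with the following property. Let $u:\T^3\to\R$ and $Z:\T^3\to\C$ have $\alpha$-H\"older seminorms at most $C$, with $|u|\le C$, $|Z|\le CN$ and $\Re Z\ge\eta$. Let $U:\Lambda\to\R$ satisfy $|U|\le\eps^{1-c_0}$ and have Lipschitz constant at most $\eps^{4/3}$. Then
\[
M=\big(\eps[Z]+i(h+\eps u+U)\sigma_2\big)^{-1},
\]
where $u$ and $Z$ act as Fourier multipliers, satisfies
\[
\big|M(x,y)-\sm_Z(e^{ik\cdot(x-y)})\big|\le C\eps^{c_0}\qquad\text{for }|x-y|\le\eps^{-c_0}.
\]
\end{lemma}

\begin{proof}
We may take $y=0$. Let $v=\nabla e$ and $S=Z/|Z|$. For $0\le t\le1$, define $M_t$ by replacing $\eps Z$ with $(\eps|Z|+t|v|^2)S$. Then $\|M_t\|\le(\eps\eta)^{-1}$. The same operator with $U=0$ is a multiplier bounded by $C(|e|+t+\eps)^{-1}$. The resolvent identity gives
\begin{equation}\label{eq:Mt}
\|M_t\|\le\frac{C\eps^{-c_0}}{t+\eps},\qquad\|M_t\delta_x\|+\|M_t^*\delta_x\|\le\frac{C\eps^{-c_0}}{\sqrt{t+\eps}} .
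\end{equation}
By \eqref{eq:Mt} at $t=0$, replacing $u$ and $Z$ by their Fej\'er means of degree $d\approx\eps^{-4c_0/\alpha}$ changes $M(x,0)$ and $\sm_Z$ by at most $C\eps^{2c_0}$. After this replacement we may work on $\Z^3$ with $U$ extended periodically, because the kernel of $M$ decays exponentially, uniformly in $U$, and $L\ge L_0(\eps)$. In the rest of the proof, $\lesssim$ allows a factor $Cd^{\,m}$ with a universal exponent $m$.

Put $J=-i\sigma_2[S]$ and
\[
L_t=-i\sigma_2M_t^{-1}=e+\eps u+U+(\eps|Z|+t|v|^2)J,\qquad A=Jv\cdot\nabla_k .
\]
The matrix $J$ commutes with $L_t-U$, and $\nabla_k$ commutes with $U$. Since $\partial_tL_t=J|v|^2$, we find
\[
[A,L_t]=\partial_tL_t+B+[Jv,U]\cdot\nabla_k,\qquad\|B\|\lesssim t+\eps,\qquad\|[Jv,U]\|\lesssim\eps^{4/3}.
\]
Consequently,
\[
\partial_tL_t^{-1}=[A,L_t^{-1}]+L_t^{-1}\big(B+[Jv,U]\cdot\nabla_k\big)L_t^{-1}.
\]
Commuting $\nabla_k$ through $L_t^{-1}$ and using \eqref{eq:Mt} gives $\|\nabla_kL_t^{-1}\delta_0\|\lesssim(t+\eps)^{-3/2}$. Also $A\delta_0=0$ and $\|A^*\delta_x\|\lesssim1$. Thus
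\[
|\partial_tM_t(x,0)|\lesssim(t+\eps)^{-1/2}+\eps^{4/3}(t+\eps)^{-2}.
\]
For $t=\eps^{1/4}$ we obtain $|M_t(x,0)-M(x,0)|\lesssim\eps^{1/8}$. At this value of $t$, dropping $\eps u$, $U$ and $\eps|Z|$ costs $\lesssim\eps N/t=\eps^{1/8}$, again by \eqref{eq:Mt}. We are left with
\[
\int e^{ik\cdot x}\,\frac{-ie\sigma_2+t|v|^2[\bar S]}{e^2+t^2|v|^4}\,\dd k .
\]
Using $e$ as a coordinate near $\cF$, we see that this differs from $\sm_Z(e^{ik\cdot x})$ by $\lesssim t\ell$. It remains to take $c_0$ small.
\end{proof}

\subsection{Reduction to a Gaussian potential}
Let $V$ be distributed according to $\PP_{\eta_0}$. We call a potential \emph{fast} if it contains only momenta $|p|>p_0$. Write $V=U+V_1+V_2$, where $V_2$ is the fast part and $U$ is the time average of $V-V_2$. Under $\gamma$ the three parts are independent.

We apply \eqref{eq:T2} to $U$, and to $V_2$ conditionally on $U$. By Lemma \ref{lem:ent} and the chain rule for entropy, there is a potential $V'$, \emph{independent of $U$} and distributed like $V_2$ under $\gamma$, such that
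\begin{equation}\label{eq:couple}
\E\|U\|^2+\E\|V_2-V'\|^2\le C\eps^2K^3|\Lambda|,\qquad\E\|V_1\|^2\le C\eps p_0^3|\Lambda| .
\end{equation}
The last bound is Lemma \ref{lem:time}, applied to each real Fourier mode with $|p|\le p_0$. Note that $p_0^3=\eps^{1+1/20}$.

For a real function or a self-adjoint matrix $B$, let $\cut_tB=\max(-t,\min(B,t))$. This map is $1$-Lipschitz in the Hilbert--Schmidt norm. By Weyl's inequalities,
\begin{equation}\label{eq:rank}
\rank(B-\cut_tB)\le(2/t)^2\|B-B'\|_2^2+(2/t)^{2j}\|B'\|_{2j}^{2j}
\end{equation}
for every self-adjoint $B'$ and $j\ge1$.

Fix $\kappa\in(0,c_0)$, small in terms of $\theta$, $\alpha$ and $c_0$. Let $U_*$ be the convolution of $\cut_{\eps^{1-\kappa}}U$ with a kernel whose Fourier transform is a smooth bump equal to one on $|p|\le p_0$ and supported in $|p|\le2p_0$. This convolution fixes $U$. Hence $|U_*|\le C\eps^{1-\kappa}$, the Lipschitz constant of $U_*$ is at most $Cp_0\eps^{1-\kappa}\le\eps^{4/3}$, and
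\begin{equation}\label{eq:Ustar}
\|U-U_*\|\le C\|U\|,\qquad\sum_x|U_x-U_{*x}|\le C\eps^{\kappa-1}\|U\|^2 .
\end{equation}
On the range of $P$ we define, with $s_\omega=\eps(\omega^2+K^{24})^{1/2}$, the commuting weights
\[
W=\big((h+U_*)^2+s_\Omega^2\big)^{-1/4},\qquad W_1=\big((h+U_*)^2+\eps^2\Omega^2+K^{10}s_\Omega^2\big)^{-1/4}.
\]
They satisfy $W_1\le W\le2K^{5/2}W_1$, and $W^2\le C\eps^{-\kappa}W_0^2$ by operator monotonicity.

The diagonal of $s((h+U_*)^2+s^2)^{-1}$ is bounded by $C$ for all $s\ge\eps$. For $s\le\eps N$ this is Lemma \ref{lem:slow} with $u=0$ and $Z=s/\eps$. For larger $s$ it follows from $|U_*|\le s$. By the spectral theorem,
\begin{equation}\label{eq:W}
W_\omega^2(x,x)\le C\ell,\qquad(W_1^4)_\omega(x,x)\le CK^{-5}s_\omega^{-1}.
\end{equation}

For a potential $Y$ let $A(Y)=WPYPW$. If $Y$ is fast, then \eqref{eq:bubble} gives
\begin{equation}\label{eq:fast}
\|A(Y)\|_2^2\le C\eps^{-2\kappa}\|Y\|^2\sum_{|\omega|\le N}p_0^{-\theta}|\eps\omega|^{\theta-1}\le C\eps^{c-1}\|Y\|^2,
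\end{equation}
since $\eps N/p_0=\eps^{1/40}$. This gain is the source of Migdal's theorem. Using \eqref{eq:fast} for $V_2-V'$ and \eqref{eq:HS} for $V_1$, we deduce from \eqref{eq:couple} that
\begin{equation}\label{eq:close}
\E\|A(V-U)-A(V')\|_2^2\le C\eps^{1+c}|\Lambda| .
\end{equation}
Let $\E'$ be the expectation over $V'$ at fixed $U$. By \eqref{eq:diag}, \eqref{eq:W} and \eqref{eq:NCK}, for $j$ large depending on $\delta$,
\begin{equation}\label{eq:tail}
\E'A(V')^2\le C\ell K^{-12},\qquad\E'\|K^5A(V')\|_{2j}^{2j}\le C\eps^{100}|\Lambda| .
\end{equation}

We can now define a regularized resolvent on the range of $P$:
\begin{gather*}
\widetilde U=W_1^{-1}\cut_{1/2}\big(W_1(U-U_*)W_1\big)W_1^{-1},\qquad\widetilde\sD=P\sD_\eta(U_*)+i\widetilde U\sigma_2,\\
\widetilde\sG(Y)=\Big(\widetilde\sD+iW^{-1}\cut_{1/(20K^5)}\big(A(Y)\big)W^{-1}\sigma_2\Big)^{-1}=:W\cR(Y)W .
\end{gather*}

\begin{lemma}\label{lem:red}
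We have $\|\cR(Y)\|\prec1$ for every real potential $Y$, and
\[
\E\big\|\Pi\big(\sG_\eta(V)-\widetilde\sG(V')\big)\Pi\big\|_1\le C|\Lambda|/K .
\]
\end{lemma}

\begin{proof}
If $\|W^{-1}D^{-1}W^{-1}\|\le r$, the twice iterated resolvent identity gives
\begin{equation}\label{eq:res}
\|W^{-1}(D+B)^{-1}W^{-1}\|\le r+r^2\|W\|^2\big(\|B\|+\|B\|^2\|(D+B)^{-1}\|\big).
\end{equation}

\subsubsection*{Analysis of $\cR$}
Consider the block $\widetilde\sD_\omega$ with $\eps\eta$ replaced by $K^5s_\omega$. Multiplied on both sides by $W_1$, it is within $1/2$ of a unitary. So its inverse has $W_1$-weighted norm at most $2$.

We lower the field from $K^5s_\omega$ to $\eps K^{12}$. By \eqref{eq:static}, the new inverse has norm at most $s_\omega^{-1}$. Thus \eqref{eq:res} bounds its $W_1$-weighted norm, and hence its $W$-weighted norm, by $10K^5$. Adding the truncation of $A(Y)$ at most doubles this. Finally we lower the field to $\eps\eta$, using \eqref{eq:res} and $\|\widetilde\sG\|\le(\eps\eta)^{-1}$. This proves $\|\cR(Y)\|\prec1$. It follows that
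\begin{equation}\label{eq:Lip}
\|\cR(Y)-\cR(Y')\|_2\prec\|A(Y)-A(Y')\|_2 .
\end{equation}
Since $\|\Pi W\|_4^4\le C|\Lambda|/\eps$, the bounds \eqref{eq:close} and \eqref{eq:Lip} give
\[
\E\big\|\Pi\big(\widetilde\sG(V-U)-\widetilde\sG(V')\big)\Pi\big\|_1\prec\eps^c|\Lambda| .
\]

\subsubsection*{Removing the truncations}
Let $\sG_P$ be the inverse of $P\sD_\eta(V)P$ on the range of $P$. By \eqref{eq:couple}, \eqref{eq:Ustar} and \eqref{eq:W},
\[
\E\|W_1(U-U_*)W_1\|_2^2\le C\eps\ell K^{-2}|\Lambda| .
\]
Together with \eqref{eq:rank}, \eqref{eq:close} and \eqref{eq:tail}, this shows that $\sG_P-\widetilde\sG(V-U)$ has expected rank at most $C\eps|\Lambda|/K$. Its norm is at most $2/(\eps\eta)$. Therefore
\begin{equation}\label{eq:GP}
\E\|\sG_P-\widetilde\sG(V-U)\|_1\le C|\Lambda|/K,\qquad\E\,m^2\prec|\Lambda|/\eps,
\end{equation}
where $m=\|\sG_P\Pi\|_2+\|\Pi\sG_P\|_2$.

\subsubsection*{Removing the frequency cutoff}
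It remains to compare $\sG_P$ with $\sG=\sG_\eta(V)$. Let $V^\flat$ be obtained from $V$ by replacing $V_x$ with its time average wherever its $\frac25$-H\"older seminorm exceeds $K\sqrt\eps$. By Lemma \ref{lem:time}, $\E\|V-V^\flat\|^2\le C\eps^{20}|\Lambda|$. By \eqref{eq:static}, applied to the time average of $V$, we have $\|\Omega\sG_\eta(V^\flat)\|\le C\eps^{-2}$. Also $\|Y\Omega^{-1}\|_2\le C\|Y\|$ for every potential $Y$. So the replacement changes $\sG$, and likewise $\sG_P$, by at most $C\eps^{-3}\|V-V^\flat\|$ in Hilbert--Schmidt norm. We may thus assume that $V=V^\flat$.

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$, and let $\Theta=\vartheta(\pm\Omega/N)$. Writing $\Theta$ as a superposition of time translations gives $\|[V,\Theta]\|\prec\sqrt\eps N^{-2/5}=\eps^{3/4}$. Since $\sigma_1\sD_\eta+i\eps\Omega$ is self-adjoint, we have $\eps N\|\Theta f\|\le4\|\sD_\eta\Theta f\|$. Thus
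\begin{equation}\label{eq:loc}
\|\Theta f\|\prec\eps^{-3/8}\|\Theta\sD_\eta f\|+\eps^{3/8}\|f\| .
\end{equation}
The same holds for $P\sD_\eta P$ and for the adjoints. With $P^\perp=1-P$ and $P'=\1(|\Omega|\le N/2)$ we get
\[
\|\sG P^\perp\|\prec\eps^{-5/8},\quad\|(1-P')\sG_P\Pi\|_2\prec\eps^{3/8}m,\quad\|\Pi\sG P^\perp\|_2\prec\eps^{3/8}\|\Pi\sG\|_2 .
\]
The time average of $V$ does not contribute to $P^\perp VP$, so $\|P^\perp VP\|\prec\sqrt\eps$. The commutator bound with $2N$ in place of $N$ gives $\|P^\perp VP'\|\prec\eps^{3/4}$. Hence $\|P^\perp V\sG_P\Pi\|_2\prec\eps^{3/4}m$. Now we use
\[
(\sG-\sG_P)\Pi=-i\sG P^\perp\sigma_2V\sG_P\Pi .
\]
This identity first gives $\|\sG\Pi\|_2\le2m$, and its analogue for the adjoints gives $\|\Pi\sG\|_2\le2m$. It then gives $\|\Pi(\sG-\sG_P)\Pi\|_1\prec\eps^{9/8}m^2$. By \eqref{eq:GP}, the mean of this is $\prec\eps^{1/8}|\Lambda|$.
\end{proof}

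\subsection{The Dyson equation}
From now on $U$ is fixed, all bounds are uniform in $U$, and all operators act on the range of $P$. Define
\[
\bar\sG=\E'\widetilde\sG(V'),\qquad\cS(B)=\E'\,PV'\sigma_2B\sigma_2V'P .
\]
By stationarity in time, $\bar\sG$ commutes with $\Omega$. Also $\Re\bar\sG\ge0$. The map $\cS$ is completely positive, $\Tr B'\cS(B)=\Tr\cS(B')B$, and $\cS(1)\le C\eps$. So $\cS$ has norm at most $C\eps$ with respect to both the operator norm and the trace norm.

\begin{lemma}[Absence of vertex corrections]\label{lem:Dyson}
We have
\begin{align*}
(\widetilde\sD+\cS(\bar\sG))\bar\sG&=1+W^{-1}\cE_1W+\cE_2,\\
\bar\sG(\widetilde\sD+\cS(\bar\sG))&=1+W\cE_1'W^{-1}+\cE_2',
\end{align*}
with $\|\cE_1\|+\|\cE_1'\|\le C\eps^c$ and $\|\cE_2\|_1+\|\cE_2'\|_1\le C\eps^{50}|\Lambda|$.
\end{lemma}

\begin{proof}
We prove the first identity; the second is obtained in the same way. For $\sG^\circ=(\widetilde\sD+iPV'P\sigma_2)^{-1}$, Gaussian integration by parts gives
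\[
\E'\big(\widetilde\sD+\cS(\sG^\circ)\big)\sG^\circ=1.
\]
By \eqref{eq:rank}, \eqref{eq:tail} and $\|\widetilde\sD\|\le C$, replacing $\sG^\circ$ by $\widetilde\sG(V')$ produces an admissible error $\cE_2$.

Write $A(V')\sigma_2=\sum_j\zeta_jA_j$, with finitely many independent standard Gaussians $\zeta_j$ and self-adjoint $A_j$. With $\cR^\circ=\cR(V')-\E'\cR(V')$, the remaining error is
\[
\cE_1=-\E'\sum_jA_j\cR^\circ A_j\cR^\circ .
\]
By \eqref{eq:fast}, the matrix $(\Tr A_jA_l)$ has norm $v^2\le C\eps^c$. By \eqref{eq:Lip} and the Gaussian Poincar\'e inequality,
\[
\E'|\Tr\cR^\circ B|^2\prec v^2\|B\|_2^2
\]
for every fixed $B$. Let $f$ be a unit vector. We apply this with $B=\sum_j|A_jf'\rangle\langle A_jf|$ and sum over $f'$ in an orthonormal basis. The result is
\[
\E'\Big\|\sum_jA_j\cR^{\circ*}A_jf\Big\|^2\prec v^2\sum_{j,l}\Tr(A_jA_l)\langle A_jf,A_lf\rangle\le v^4\sum_j\|A_jf\|^2\le v^4,
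\]
where the last step uses \eqref{eq:tail}. Since $\|\cR^\circ\|\prec1$, we conclude that $\|\cE_1\|\prec v^2$.
\end{proof}

We compare $\bar\sG$ with an operator built from the solution $Z$ of \eqref{eq:El}. The right side of \eqref{eq:El} extends $Z$ to $\T^3$. Put
\[
u(k)=-T\sum_\nu{\rm p.v.}\int\frac{\lambda(\nu,k-k')}{e(k')}\,\dd k',\qquad\Sigma=\eps\big([\cK S]+iu\sigma_2\big),
\]
and let $M=(\sD_\eta(U_*)+\Sigma)^{-1}$. Since $\lambda(\nu,\cdot)\in C^{2\alpha}$, we have $u\in C^\alpha$, and Lemma \ref{lem:slow} applies to each block $M_\omega$. By \eqref{eq:res} with $D=\sD_{K^{12}}(U_*)$,
\begin{equation}\label{eq:M}
\|W^{-1}MW^{-1}\|\prec1 .
\end{equation}

\begin{lemma}\label{lem:M}
We have $\Sigma-\cS(M)=B+B'$, where $B$ and $B'$ commute with $\Omega$ and
\[
\Re B\ge0,\qquad\|B_\omega\|\le\frac{C\eps}{1+N-|\omega|},\qquad\|B'\|\le C\eps^{1+c}.
\]
\end{lemma}

\begin{proof}
Since $\sigma_2[\bar S]\sigma_2=[S]$, the definitions give
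\begin{equation}\label{eq:Sigma}
\Sigma(\omega,k)=\eps T\sum_{\omega'}\sigma_2\,\sm_{Z(\omega',\cdot)}\big(\lambda(\omega-\omega',k-\cdot)\big)\,\sigma_2 .
\end{equation}
Let $B$ be the part of this sum with $|\omega'|>N$. It has the stated properties because $\lambda>0$ and $\Re S>0$.

The operator $\cS(M)$ is given by \eqref{eq:VBV}, applied to $\sigma_2M\sigma_2$ with
\[
a=g^2\1(|p|>p_0)(1+\nu^2-g^2\chi_\eps)^{-1}.
\]
Let $\lambda_d$ be the Fej\'er mean of $\lambda$ in $p$, of degree $d\approx\eps^{-c_0/4}$. By \eqref{eq:chieps},
\[
|a-\lambda_d|\le\frac C{1+\nu^2}\Big(\eps^{\theta/10}+d^{-\alpha}+\1(|p|<\eps^{1/10})+\1(|\nu|>\eps^{-1/2})\Big).
\]
By \eqref{eq:M} and $W^2\le C\eps^{-\kappa}W_0^2$, replacing $a$ by $\lambda_d$ costs
\[
\prec\eps^{1-\kappa}\sup_{\omega,k}\sum_\nu\int_p|a-\lambda_d|(\nu,p)\,W_0^2(\omega-\nu,k-p)\le C\eps^{1+c}
\]
in norm. Here we used that a ball of radius $r$ contributes at most $Cr^2\ell$ to $\int_kW_0^2$, and that $\kappa$ is small.

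After this replacement only the entries $M_{\omega'}(x,y)$ with $|x-y|\le2d$ occur. We replace them by the values in Lemma \ref{lem:slow}, at a cost $Cd^3\eps^{1+c_0}$ by the Schur test. This gives the part $|\omega'|\le N$ of \eqref{eq:Sigma}, with $\lambda_d$ in place of $\lambda$. Finally, $\|(\lambda-\lambda_d)(\nu,\cdot)\|_{C^\alpha}\le Cd^{-\alpha}(1+\nu^2)^{-1}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Lemma \ref{lem:green}]
By translation invariance, each matrix entry in the statement has the form $|\Lambda|^{-1}\E\Tr J\sG_\eta(V)$, with $J=\Pi J\Pi$ and $\|J\|\le1$. By Lemmas \ref{lem:slow} and \ref{lem:red}, it suffices to show that $Y=\bar\sG-M$ satisfies
\begin{equation}\label{eq:goal}
\E|\Tr JY|\prec\eps^c|\Lambda| .
\end{equation}
All operators below commute with $\Omega$.

\subsubsection*{Ward inequalities}
Let $\Gamma_1=\eps\eta+\cS(\Re\bar\sG)$ and $\Gamma_2=\eps\eta+\Re\Sigma$. Both are at least $\eps\eta$. Moreover $\|\Gamma_1\|\prec\eps$ by \eqref{eq:diag} and \eqref{eq:W}, and $\Gamma_2\le C\eps$. Since $M^*\Gamma_2M=\Re M$, Lemma \ref{lem:M} gives
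\begin{equation}\label{eq:ward2}
\cS(M^*\Gamma_2M)\le\Gamma_2-\eps\eta/2\le(1-C^{-1})\Gamma_2 .
\end{equation}
Next we multiply the second identity of Lemma \ref{lem:Dyson} by $\bar\sG^*$ from the right and take real parts. This gives
\[
\bar\sG\Gamma_1\bar\sG^*\le\mathsf N+\Re(\cE_2'\bar\sG^*),\qquad\mathsf N:=\Re\bar\sG+\eps^cW^2 .
\]
Hence $Q=\mathsf N^{-1/2}\bar\sG\Gamma_1^{1/2}$ satisfies $\Tr(QQ^*-1)_+\le\eps^{40}|\Lambda|$. Let $Q'$ be obtained from $Q$ by lowering to $1$ all singular values that exceed $1$, and put $\sG'=\mathsf N^{1/2}Q'\Gamma_1^{-1/2}$. Then $\|\sG'-\bar\sG\|_1\le\eps^{30}|\Lambda|$ and $\sG'\Gamma_1\sG'^*\le\mathsf N$. Since $\cS(W^2)\le C\eps\ell$,
\begin{equation}\label{eq:ward1}
\cS(\sG'\Gamma_1\sG'^*)\le\Gamma_1 .
\end{equation}

\subsubsection*{The equation for $Y$}
Inserting the first identity of Lemma \ref{lem:Dyson} in $Y=M(M^{-1}\bar\sG-1)$, we obtain $Y+M\cS(Y)\sG'=\cE$, where
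\begin{multline*}
\cE=M(W^{-1}\cE_1W+\cE_2)+M(\Sigma-\cS(M))\bar\sG\\
-iM\widetilde U\sigma_2\bar\sG+M\cS(Y)(\sG'-\bar\sG).
\end{multline*}
We estimate each block in trace norm, using the weighted bounds on $M$ and $\bar\sG$ together with $\|W_\omega\|^2\le|\eps\omega|^{-1}$ and $\Tr W_\omega^2\le C\ell|\Lambda|$. The first and last terms are $\prec\eps^c|\Lambda|$. So is the second one, by Lemma \ref{lem:M} and $|\omega|(1+N-|\omega|)\ge N/C$. For the third one,
\[
\|(W\widetilde UW)_\omega\|_1\prec\|(W_1(U-U_*)W_1)_\omega\|_1\le C\ell\sum_x|U_x-U_{*x}| .
\]
By \eqref{eq:Ustar} we conclude that
\begin{equation}\label{eq:err}
\sup_\omega\|\cE_\omega\|_1\prec\eps^c|\Lambda|+\eps^{\kappa-2}\|U\|^2 .
\end{equation}

\subsubsection*{The dual equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\langle f,\cS(BB')f'\rangle|^2\le\langle f,\cS(BB^*)f\rangle\langle f',\cS(B'^*B')f'\rangle .
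\end{equation}
Combined with \eqref{eq:ward2} and \eqref{eq:ward1}, this shows that $\Xi\mapsto\cS(\sG'\Xi M)$ contracts the norm $\|\Gamma_1^{-1/2}\Xi\Gamma_2^{-1/2}\|$ by a factor $(1-C^{-1})^{1/2}$. Hence the equation
\[
\Xi+\cS(\sG'\Xi M)=J
\]
has a solution with $\|\Xi\|\prec1$, and $\Tr JY=\Tr\Xi\cE$.

We also need decay in the frequency. The diagonal entries of $\sG'\sG'^*\le\mathsf N/(\eps\eta)$ are $\prec\eps^{-1}$, and those of $(M^*M)_\omega$ are $\prec|\eps\omega|^{-1}$. Applying \eqref{eq:CS} and \eqref{eq:diag} to each block gives
\[
\|\Xi_\omega\|\prec\1(\omega=\omega_0)+\sum_{\omega'}\frac{|\omega'|^{-1/2}\,\|\Xi_{\omega'}\|}{1+(\omega-\omega')^2}.
\]
Two iterations yield $\|\Xi_\omega\|\prec|\omega|^{-1}$, so that $\sum_{|\omega|\le N}\|\Xi_\omega\|\prec1$. Therefore $|\Tr JY|\prec\sup_\omega\|\cE_\omega\|_1$, and \eqref{eq:goal} follows from \eqref{eq:err} and \eqref{eq:couple}.
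\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
The theorem follows from \eqref{eq:rep} and Lemma \ref{lem:green} with $\eta_0=\eta$. The first part of the corollary then follows from Lemma \ref{lem:El}.

For the second part, let $D=\eps\partial_t+h+V$. The upper left entry of $\sG_\eta(V)/\eta$ is $\eps(D^*D+\eps^2\eta^2)^{-1}$, which decreases with $\eta$. So for $0<\eta_0\le\eta$, Lemma \ref{lem:green} gives
\[
\frac{F(\omega,0)|_{\eta_0}}{\eta_0}\ge\frac1\eta\,\E_{\PP_{\eta_0}}\sG_\eta(V)_\omega(0,0)_{11}=\frac\pi\eta\int_\cF\Re S(\omega,k)\,\dd\varrho(k)+O(\eps^\delta),
\]
uniformly in $\eta_0$, where $S$ is the solution at field $\eta$. In finite volume, $F$ is smooth in the field and vanishes at zero field. We let $\eta_0\to0$, then $L\to\infty$, then $\eps\to0$, and finally $\eta\to0$. Under \eqref{eq:crit} the integral has a positive limit, so the right side diverges.
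\end{proof}

\end{document}
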